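# Mixing at low Reynolds numbers within a logarithmic length using a weakly deformed pipe

Claude

*Autonomous unpublished manuscript*

**Liquids mix slowly at low Reynolds number, $Re$. In a straight pipe the required length is proportional to the Péclet number, $Pe$. Groisman and Steinberg [1] shortened it greatly by adding polymers, which make the flow in a curved channel irregular. The length then grows as $Pe^{1/4}$, because unmixed liquid lingers at the walls [2,3]. Logarithmic growth has been reported for steady flow in grooved channels [4], but to our knowledge it has not been proved for any channel. Here we prove that there are rigid pipes, arbitrarily close to a straight circular one, in which steady pressure-driven flow of a Newtonian liquid mixes every inlet distribution over a length of order $\log Pe$. The proof treats the full equations for the velocity and the concentration, with no-slip walls, and it includes $Re=0$. The variance keeps decaying at least on this length scale all the way downstream, so the walls cause no slow final stage. No nearly circular pipe has a mixing length of smaller order.**

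Steady duct flows can have chaotic streamlines [5], and the exponential decay of concentration fluctuations along such flows has been studied in models of porous networks [6]. The rigorous results concern other settings. Mixing times of order $\log Pe$ are known in periodic domains, for stochastically forced fluids [7] and for prescribed alternating shears [8]. For random flows without boundaries, stretching on average leads to decay in negative Sobolev norms [9,10], and such decay implies enhanced dissipation [11]. MacKay [12] constructed a steady mixing vector field with no-slip walls, but left open how to drive it.

A pipe adds three difficulties. Only the wall can be chosen, and the velocity must follow from it. The liquid is at rest on the wall. Finally, both governing equations are elliptic, so the solution at each place depends on the pipe further downstream.

We measure lengths in pipe radii. Let $\mathbb D$ be the unit disc, $w=1-|x|^2$ the Poiseuille profile and $d\mu=w\,dx$ the flux measure. The pipe is $r<1+h(\alpha,z)$, $z\in\mathbb R$, with cross-sections $S_z$. The velocity obeys
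$$Re\;u\cdot\nabla u=\Delta u-\nabla P,\qquad \nabla\cdot u=0,\qquad u|_{\rm wall}=0,\qquad \int_{S_z}u_z=\pi/2. \tag{1}$$
If $Re$ and $\|h\|_{C^8}$ are below an absolute constant, (1) has a unique solution near Poiseuille flow (Note 1). We call such pipes nearly circular.

A dye is fed in at $z=0$ with concentration $c_0\in L^2(S_0,u_zdx)$. For $z>0$ it obeys $u\cdot\nabla c=\kappa\Delta c$, where $\kappa=1/Pe\le1$. The wall is impermeable, and $u_zc-\kappa\partial_zc=u_zc_0$ at the inlet. Precisely, $\nabla c\in L^2$ and
$$\int_{z>0}(\kappa\nabla c-uc)\cdot\nabla\phi=\int_{S_0}u_zc_0\phi \tag{2}$$
for all $\phi\in H^1$ of bounded support. Let $\bar c$ be the flux average of $c_0$. For nonconstant $c_0$ we measure the inhomogeneity by
$$M_2(z)=\int_z^{z+1}\!\!\int_{S_{z'}}u_z(c-\bar c)^2\;\Big/\int_{S_0}u_z(c_0-\bar c)^2 .$$

**Theorem.** *Let $k\ge8$ and $\varepsilon>0$. There are constants $\ell,C,Re_0>0$ and finitely many smooth pipe elements of length $\ell$, circular near their ends and with $\|h\|_{C^k}\le\varepsilon$, with the following property. Take a straight pipe for $z<0$, continue it by elements drawn independently and uniformly, and fix $0\le Re\le Re_0$. For almost every such pipe there is $Pe_0$ such that*
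$$M_2(z)\le C\exp\Big(-\frac{z}{C\log Pe}\Big)\quad\text{for all } Pe\ge Pe_0,\ \text{all } c_0,\ \text{all } z\ge0. \tag{3}$$
*Conversely, in any nearly circular pipe and for any fixed nonconstant $c_0$, one has $M_2(z)\ge1-o(1)$ uniformly on $z\le C^{-1}\log Pe$ as $Pe\to\infty$.*

Below, $C$ denotes constants independent of $Pe$, $c_0$, $z$ and the order of the elements. We take $\bar c=0$ and $\int_{S_0}u_zc_0^2=1$.

We begin with the balance of variance. On a finite pipe $0<z<L$, add the outflow term $\int_{S_L}u_zc\phi$ to the left side of (2). At $\phi=c$ that side then equals $\kappa\int|\nabla c|^2+\frac12\int_{S_0\cup S_L}u_zc^2$. The Lax–Milgram lemma and the limit $L\to\infty$ give a solution of (2).

Test functions of $z$ alone show that $\int_{S_z}(u_zc-\kappa\partial_zc)=0$. Poincaré's inequality therefore gives $\int c^2\le C\int|\nabla c|^2$ on every slab of unit length. In particular $c\in H^1$. Testing with $c$ times a function of $z$ now yields
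$$\mathcal E(z):=2\kappa\int_{z'>z}|\nabla c|^2=\int_{S_z}(u_zc^2-2\kappa c\,\partial_zc),\qquad \mathcal E(0)=\int_{S_0}u_z(2c_0c-c^2)\le1 .$$
The last identity also gives uniqueness. On the slab between $z$ and $z+1$ we obtain
$$\Big|M_2(z)-\int_z^{z+1}\mathcal E\Big|\le C\kappa\int_{\rm slab}|\nabla c|^2,\qquad\text{hence}\qquad M_2(z)\le C\mathcal E(z). \tag{4}$$

The converse part of the theorem follows quickly. Choose a smooth $\phi$ of unit norm on $S_0$ with $\int u_zc_0\phi\ge1-\delta$, and continue it as a constant along streamlines. The streamline equation is uniformly Lipschitz (Note 1), so $|\nabla\phi|\le C_\phi e^{Cz}$. Test (2) with $\phi\chi$, where $\chi$ falls linearly from 1 to 0 on $[z,z+1]$. Since $\kappa\int|\nabla c|^2\le1$,
$$M_2(z)^{1/2}\ge\int_{\rm slab}u_zc\phi\ge1-\delta-C_\phi\kappa^{1/2}e^{Cz}.$$
This proves the converse. To prove (3), we find which streamline maps a wall can produce, show that random products of these maps mix, and then restore diffusion.

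*A slow cycle of elliptic and triangular deformations produces a pair of vortices.* This is a geometric phase, like that of cyclically deformed containers [13]. We compute it from the lubrication equations (see, for example, [14]), whose error is bounded in Note 1.

Write $\zeta=x_1+ix_2$ and $\rho=|\zeta|^2$, and identify plane vectors with complex numbers. For small $p=(a,b)\in\mathbb C^2$ let
$$w_p=\nu_p\big(1-\rho+2\,\mathrm{Re}(a\zeta^2+b\zeta^3)\big),$$
and let $\Omega_p$ be the component of $\{w_p>0\}$ containing the origin. The constant $\nu_p=1+O(|p|^2)$ makes the flux $\pi/2$. Along a path $p(\tau)$ define the transverse velocity $v$ by the plane Stokes problem
$$\Delta v=\nabla q,\qquad \nabla\cdot v=-\partial_\tau w_p\ \text{ in }\Omega_p,\qquad v|_{\partial\Omega_p}=0. \tag{5}$$
The field $V=v/w_p$ is smooth up to the boundary and linear in $\dot p$. Since $\partial_\tau w_p+\nabla\cdot(w_pV)=0$, its flow follows the moving boundary and transports $w_p\,dx$. Each loop based at $p=0$ thus defines a smooth diffeomorphism of $\overline{\mathbb D}$ preserving $\mu$. We call it a loop map.

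Take $a,b$ real and write $v=\dot a\,v_a+\dot b\,v_b$, and likewise for $V$. A square loop of side $\delta$ has the map $\mathrm{id}\pm\delta^2Y+O(\delta^3)$ in $C^2$. The sign is set by the orientation, and
$$Y=\partial_aV_b-\partial_bV_a+[V_a,V_b]\quad\text{at }p=0 .$$
At $p=0$ the solutions of (5) are $v_a=w\bar\zeta$ and $v_b=w\bar\zeta^2$. Indeed, their divergences are $-2\,\mathrm{Re}\,\zeta^2$ and $-2\,\mathrm{Re}\,\zeta^3$, and their vorticities are harmonic. Hence $[V_a,V_b]=2\rho-\zeta^2$. Differentiating $v=w_pV$ gives
$$wY=(\partial_av_b-\partial_bv_a)+\rho(\zeta^2-\rho)+w(2\rho-\zeta^2).$$
The first bracket is a solenoidal Stokes flow. Since $wY$ vanishes on the circle, that flow has boundary value $1-\zeta^2$. By uniqueness it equals $2\rho-1-\zeta^2$. Thus $Y=-X$, where
$$X=1-3\rho+2\zeta^2=w\cos\alpha\;e_r+(5\rho-1)\sin\alpha\;e_\alpha . \tag{6}$$
The field $wX$ has the stream function $\Psi=w^2x_2$.

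Repeat $n$ times the suitably oriented square with $\delta^2=t/n$. As $n\to\infty$ the loop maps converge in $C^1$ to $f=\exp(tX)$, while the amplitude of the deformation tends to zero. Loops can be joined, and they can be turned about the axis. Consequently, **every finite product of rotated copies $R^{-1}fR$ is a $C^1$ limit of loop maps of arbitrarily small amplitude.**

We need one more property of $f$, valid for every $t>0$. The point $(r,0)$, $0<r<1$, moves outwards, and $f$ preserves $\mu$. So the analytic function $|f(x)|^2$ is not constant on the circle $|x|=r$. On each such circle, $|x|$ and $|f(x)|$ are therefore local coordinates near all but finitely many points. It follows that
$$\text{if }\phi\text{ and }\phi\circ f\text{ are both radial, then }\phi\text{ is constant a.e.} \tag{7}$$

*Randomly turned vortex pairs stretch the liquid and draw it away from the wall.* Let $G_n=(fR_{\beta_n})\cdots(fR_{\beta_1})$, with independent uniform rotation angles $\beta_i$. For a map $g$ preserving $\mu$ and a unit covector $\xi$, put
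$$J_g(x)=\det Dg(x)=\frac{w(x)}{w(gx)},\qquad L_g(x,\xi)=|Dg(x)^{-T}\xi| .$$
We claim that there are $t>0$ and $0<s<1/2$ for which
$$\sup_{x\in\overline{\mathbb D},\,|\xi|=1}\mathbb E\big[J_{G_n}L_{G_n}^{-2s}\big]\longrightarrow0 . \tag{8}$$

Consider first the wall. There $f$ restricts to a circle map $\hat f$, the flow of $4\sin\alpha\,\partial_\alpha$. The normal stretching factor is $1/J_f$, so $J_f=\hat f'/J_f$, that is, $J_f=(\hat f')^{1/2}$. The derivative $\hat f'$ has mean 1 and is not constant. Jensen's inequality gives
$$\mathbb E\log J_{G_1}<0,\qquad \mathbb E J_{G_1}^{3/2}<1\qquad\text{on }\partial\mathbb D. \tag{9}$$
Thus the skin-friction lines converge on average, and incompressibility lifts the liquid off the wall at an exponential rate per unit length. By continuity, $\mathbb E\,w(G_1x)^{-3/2}\le\varrho\,w(x)^{-3/2}+C$ throughout the disc, with $\varrho<1$. Iterating gives
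$$\sup_{n,x}\mathbb E J_{G_n}(x)^{3/2}<\infty . \tag{10}$$

In the interior we combine strong shear with random turning, in the spirit of [15]. The flow of $X$ conserves $\xi\cdot X$, and $|X|\le4$. Therefore
$$L_f(x,\xi)\ge|\xi\cdot X(x)|/4. \tag{11}$$
By (6), $R_\beta\xi\cdot X(R_\beta x)$ is a sinusoid in $\beta$ with amplitude at least $A(x)=\min(w,|5\rho-1|)$. Hence
$$l_t(x):=\min_\xi\mathbb E\log L_{G_1}(x,\xi)\ge\log(A(x)/8).$$
This lower bound is integrable and independent of $t$.

In each half-disc $\pm x_2>0$, the function $\Psi$ has one critical point, and all other orbits are closed. Their period $\mathcal T(\Psi)$ is analytic. It diverges as $\Psi\to0$, since the orbits approach the rest points $(\pm1,0)$. So $\mathcal T'\ne0$ on almost every orbit. After $j$ periods a covector $\xi$ becomes $\xi+j\mathcal T'(\xi\cdot X)\nabla\Psi$. Thus, for almost every $x$, $L_f\to\infty$ as $t\to\infty$, locally uniformly on $\{\xi\cdot X\ne0\}$.

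Apply Fatou's lemma in $\beta$ to the logarithm of the ratio of the two sides of (11), along any convergent sequence of minimizing covectors. It shows that $l_t(x)\to\infty$ almost everywhere. A second application gives $\int l_t\,d\mu\to\infty$. We fix $t$ so that the $\mu$-average of $l_t$ is at least 1.

Now consider the Markov chain of positions and unit covectors on $\overline{\mathbb D}\times S^1$. Each stationary measure splits into a wall part and an interior part, both stationary. The interior part projects to a multiple of $\mu$. Indeed, the origin is left at once, and from any other interior point the next radius has a density. The following rotation is uniform, so the projection is absolutely continuous. By (7), $\mu$ is ergodic, which identifies the projection.

Since $\log w$ is integrable, $\int\log J_g\,d\mu=0$. By (9) we can therefore choose $B>0$ so that $\mathbb E(\log L_{G_1}-B\log J_{G_1})$ has average at least 1 under every stationary probability measure. It follows that, for some $n$,
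$$\mathbb E(\log L_{G_n}-B\log J_{G_n})\ge n/2\quad\text{for all }(x,\xi).$$
Otherwise, time averages of the laws started at violating points would have a stationary limit with average at most $1/2$.

Expanding the exponential gives $\sup\mathbb E[J_{G_n}^{Bs_0}L_{G_n}^{-s_0}]<1$ for some small $s_0<\min(1,1/B)$. By the Markov property this supremum tends to zero as $n\to\infty$. Choose $\vartheta\in(0,1)$ with $\vartheta Bs_0+\frac32(1-\vartheta)=1$. Hölder's inequality and (10) then give (8), with $2s=\vartheta s_0$.

*The stretching makes a negative Sobolev norm contract.* Write $T_g\theta=\theta\circ g^{-1}$. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mu)$, and let $L^2_0$ be its mean-zero subspace. Let $\mathcal X$ consist of the elements of $H^{-s}(\mathbb R^2)$ supported in $\overline{\mathbb D}$ with $\int\theta w=0$, and let $N$ be their $H^{-s}$ norm. We claim that for every $\delta>0$ there is $n$ with
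$$\mathbb E\,N(T_{G_n}\theta)^2\le\delta\,N(\theta)^2\qquad\text{for all }\theta\in\mathcal X. \tag{12}$$

High frequencies are treated as in [9,10]. Extend $f$ to the plane by cutting off $X$ outside the disc. The form $N(T_g\theta)^2$ is that of a pseudodifferential operator with principal symbol $J_g|Dg^{-T}\xi|^{-2s}$. Fix $n_1$ for which the supremum in (8) is below $1/4$. For quadratic forms $Q$ on $\mathcal X$ put $\mathcal KQ(\theta)=\mathbb E\,Q(T_{G_{n_1}}\theta)$. Gårding's inequality gives
$$\mathcal KN^2\le\tfrac12N^2+C\|\cdot\|_{H^{-1}}^2 . \tag{13}$$

For low frequencies, we show that $f$ and the rotations have no common finite-dimensional invariant subspace $W\ne0$ in $L^2_0$. Let $Z=\partial_\alpha$ and $\phi\in W$. Then $Z\phi$ and $(f_*Z)\phi$ lie in $W$. The two fields are independent off a closed null set, so $\phi\in H^1_{\rm loc}$ there.

Put $K^2=\sum|\nabla\phi_i|^2$, summed over an orthonormal basis of $W$. For $\|\phi\|=1$, the chain rule applied to $T_{G_n}\phi$ gives
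$$|DG_n(x)^{-T}\nabla\phi(x)|\le K(G_nx).$$
When $x$ is distributed by $\mu$, the law of the right side does not depend on $n$. By (8) and $J_{G_n}(x)\ge w(x)$, the left side diverges in probability wherever $\nabla\phi\ne0$. Hence $Z\phi=0$ for all $\phi\in W$, and (7) forces $W=0$.

By strict convexity, a fixed vector of $\mathbb E[T_{G_1}\otimes T_{G_1}]$ in $L_0^2\otimes L_0^2$ is a Hilbert–Schmidt operator commuting with $T_f$ and the rotations. If it were nonzero, an eigenspace of its modulus would be such a $W$. The mean ergodic theorem therefore shows that $\mathbb E\langle T_{G_n}\theta,\phi\rangle^2\to0$ in Cesàro mean, for $\theta,\phi\in L^2_0$. On uniformly bounded functions, $N$ is continuous for the weak topology of $L^2(\mu)$. Thus
$$\liminf_{j\to\infty}\mathcal K^jN^2(\theta)=0\qquad\text{for every bounded }\theta\in\mathcal X. \tag{14}$$

To obtain (12), it is enough to show that $\mathcal K$ has spectral radius $r_*<1$ on bounded forms. Suppose $r_*\ge1$, and for $\lambda>r_*$ set $Q_\lambda=\sum_{j\ge0}\lambda^{-j}\mathcal K^jN^2$. Then
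$$\mathcal KQ_\lambda=\lambda(Q_\lambda-N^2)\le\lambda(1-1/\|Q_\lambda\|)Q_\lambda .$$
Since $\mathcal K$ preserves order and $Q_\lambda\ge N^2$, this gives $r_*\le\lambda(1-1/\|Q_\lambda\|)$. So $\|Q_\lambda\|\to\infty$ as $\lambda\downarrow r_*$.

Along a subsequence, $\hat Q_\lambda=Q_\lambda/\|Q_\lambda\|$ converges pointwise to a form $0\le Q\le N^2$ with $\mathcal KQ=r_*Q$. By (14), $Q$ vanishes on a dense set, so $Q=0$. On the other hand, (13) gives
$$\hat Q_\lambda\le(\tfrac12+o(1))N^2+C\|\cdot\|^2_{H^{-1}} .$$
Take unit vectors $\theta_\lambda\rightharpoonup\theta$ with $\hat Q_\lambda(\theta_\lambda)\to1$. The embedding $\mathcal X\subset H^{-1}$ is compact, so $\limsup\hat Q_\lambda(\theta_\lambda-\theta)\le1/2$. Hence $Q(\theta)^{1/2}\ge1-2^{-1/2}$. This contradiction proves (12).

*The contraction survives in an actual pipe.* Let $\mathcal G=-w^{-1}\Delta$ with Neumann conditions, that is, the operator on $L^2(\mu)$ with the form $\int_{\mathbb D}|\nabla\phi|^2dx$. Choose the integer $j$ with $2^{-j}\le\kappa<2^{1-j}$, and put $\Pi=(1+2^{-j}\mathcal G)^{-1}$. For all large $j$, Note 2 gives
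$$N(\Pi\theta)\le C_1N(\theta),\qquad N(T_g\theta)\le C_1N(\theta), \tag{15}$$
where $g$ is any 2-bi-Lipschitz map preserving $\mu$. The constant $C_1$ depends only on $s$.

Use (12) with $\delta=C_1^{-6}/4$. Up to a final rotation, which does not change $N$, the map $G_n$ is a product of rotated copies of $f$. Cut the torus of angles into $I$ equal small cubes. In each cube approximate that product in $C^1$ by one loop map $g_i$. By (15),
$$\frac1I\sum_{i=1}^IN(T_{g_i}\theta)^2\le\tfrac14C_1^{-4}N(\theta)^2 . \tag{16}$$

Parametrize the loops smoothly as $p_i(\tau)$, $0\le\tau\le1$, with $p_i=0$ outside $[\frac13,\frac23]$. **The $i$-th element is the pipe with cross-sections $\Omega_{p_i(z/\ell)}$.** It has $\|h\|_{C^k}\le\varepsilon$ if the loops have small amplitude and $\ell$ is large.

Let $\omega=(\omega_1,\omega_2,\dots)$ be the sequence of elements. Let $F_n(\omega)$ be the exact streamline map through the $n$-th one, in coordinates in which the flux measure at every joint is $\mu$. Note 1 shows that for any $\eta>0$, if $\ell$ is large and $Re_0$ is small, then
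$$\|F_n(\omega)-g_{\omega_n}\|_{C^2}\le\eta,\qquad \|F_i(\omega)-F_i(\omega')\|_{C^2}\le\eta^{\,n+1-i}\quad(i\le n), \tag{17}$$
whenever $\omega$ and $\omega'$ share their first $n$ entries.

The dependence on downstream elements can be removed by a change of coordinates, as in Sinai's lemma [16]. Let $\Phi_n=F_n\cdots F_1$. Let $\omega^n$ be $\omega$ with all entries after the $n$-th replaced by 1. The numbers $d_i=\|\Phi_i(\omega)\Phi_i(\omega^n)^{-1}-\mathrm{id}\|_{C^1}$ satisfy $d_0=0$ and, by the chain rule,
$$d_i\le\Lambda\,(d_{i-1}+\eta^{\,n+1-i}),$$
where $\Lambda$ depends only on the loops. If $2\Lambda\eta\le1$, induction gives $d_i\le2\Lambda\eta^{\,n+1-i}$.

So $\sigma_n=\Phi_n(\omega)\Phi_n(\omega^n)^{-1}$ is within $2\Lambda\eta$ of the identity, uniformly in $n$. The map
$$\tilde F_n=\sigma_n^{-1}F_n\sigma_{n-1}=\Phi_n(\omega^n)\,\Phi_{n-1}(\omega^{n-1})^{-1}$$
depends only on $\omega_1,\dots,\omega_n$. Fix $\eta$, and with it $\ell$ and $Re_0$, so that $\tilde F_ng_{\omega_n}^{-1}$ is always 2-bi-Lipschitz. With $T_n=T_{\tilde F_n}$, (15) and (16) give
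$$\mathbb E\big[N(\Pi T_n\theta)^2\mid\omega_1,\dots,\omega_{n-1}\big]\le\tfrac14N(\theta)^2 . \tag{18}$$

Now let $m=4j$, and consider $\mathcal P_n=\Pi T_{n+m}\cdots\Pi T_{n+1}$ on $L^2_0$. By Neumann regularity, $\Pi$ maps $L^2(\mu)$ to $H^2(\mathbb D)$ with norm at most $C2^j$. Duality gives $\|\Pi\theta\|\le C2^jN(\theta)$. The embedding $H^2(\mathbb D)\subset L^2(\mathbb D)$ is Hilbert–Schmidt, so $\sum_iN(\Pi e_i)^2\le C2^{2j}$ for any orthonormal basis $(e_i)$ of $L_0^2$. Use these bounds for the two outer factors of $\mathcal P_n$, and (18) for the others. Then
$$\mathbb E\big[\|\mathcal P_n\|_{HS}^2\mid\omega_1,\dots,\omega_n\big]\le C2^{4j}4^{-m}=C2^{-4j}.$$

Divide the pipe into blocks of $m+1$ elements. Call the block starting at $z=n\ell$ good if $\|\mathcal P_n\|\le1/2$. Given the preceding blocks, a block is bad with probability at most $C2^{-4j}$. The probability that, for some $i$, more than half of the first $i$ blocks are bad is at most
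$$\sum_{i\ge1}2^i(C2^{-4j})^{i/2}=O(2^{-2j}).$$
By the Borel–Cantelli lemma, **almost surely, for all large $j$ and all $i$, at least half of the first $i$ blocks are good.**

*A good block removes a fixed fraction of the true variance.* This last step is deterministic. It is related to Haraux's comparison of damped and undamped motions [17], but it compares two kinds of damping and loses no factor of $m$.

Label each streamline by its position at $z=n\ell$, transformed by $\sigma_n^{-1}$. For $|z-n\ell|\le\ell$, the label $x$ and the height $z$ are uniformly bi-Lipschitz coordinates. In them $\int c\,u\cdot\nabla\phi=\iint c\,\partial_z\phi\,d\mu\,dz$. Write $c_n(x,z)$ for the concentration in these coordinates, so that $c_{n+1}=T_{n+1}c_n$. Put
$$\bar\theta_n=\int_{n\ell}^{n\ell+1}c_n\,dz ,$$
and let $\theta_n$ be its projection on $L^2_0$.

Test (2) with $\int_{n\ell}^z(c_n-\bar\theta_n)\,dz'$ on this slab, extended by zero. Its gradient is bounded in $L^2$ by a multiple of that of $c$. Hence $\int\|c_n-\bar\theta_n\|^2dz\le C\kappa\int_{\rm slab}|\nabla c|^2$. Also $\langle\bar\theta_n,1\rangle=\kappa\int_{\rm slab}\partial_zc$. Together with (4), this gives
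$$\Big|\,\|\theta_n\|^2-\int_{n\ell}^{n\ell+1}\mathcal E\,\Big|\le C\kappa\int_{\rm slab}|\nabla c|^2 . \tag{19}$$

Let $e=\theta_{n+1}-T_{n+1}\theta_n$ and $D_n=\mathcal E(n\ell)-\mathcal E((n+2)\ell)$. From the definitions,
$$\kappa\int_{\mathbb D}\big(|\nabla T_{n+1}\theta_n|^2+|\nabla e|^2\big)\le CD_n .$$
Next test (2) with $\phi(x)\chi(z)$ in the coordinates of index $n+1$. Here $\phi$ has mean zero, and $\chi$ rises linearly from 0 to 1 on the slab at $n\ell$ and returns linearly to 0 on the slab at $(n+1)\ell$. The result is
$$\langle e,\phi\rangle^2\le C\kappa D_n\int_{\mathbb D}|\nabla\phi|^2 .$$
Thus $\langle e,\mathcal G^{-1}e\rangle\le C\kappa D_n$, and the choice $\phi=e$ gives $\|e\|^2\le CD_n$.

On $L_0^2$ we have $1-\Pi\le2^{-j}\mathcal G$ and $(1-\Pi)^{-1}=1+2^j\mathcal G^{-1}$. With $y_n=(1-\Pi)^{1/2}T_{n+1}\theta_n+(1-\Pi)^{-1/2}e$, it follows that
$$\theta_{n+1}=\Pi T_{n+1}\theta_n+(1-\Pi)^{1/2}y_n,\qquad\|y_n\|^2\le CD_n . \tag{20}$$

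Because $\Pi^2+(1-\Pi)\le1$, any two vectors satisfy
$$\|\Pi\theta+(1-\Pi)^{1/2}y\|^2\le\|\theta\|^2+\|y\|^2 .$$
The errors in (20) therefore add in squares. Let $\mathcal D=\mathcal E(n\ell)-\mathcal E((n+m+1)\ell)$ be the dissipation in the block. Then
$$\|\theta_{n+m}-\mathcal P_n\theta_n\|^2\le\sum_{i=n}^{n+m-1}\|y_i\|^2\le C\mathcal D .$$
For a good block, this and (19) give
$$\mathcal E(n\ell)-\mathcal D\le\|\theta_{n+m}\|^2+C\mathcal D\le\tfrac12\|\theta_n\|^2+C\mathcal D\le\tfrac12\mathcal E(n\ell)+C\mathcal D .$$
Hence $\mathcal D\ge\mathcal E(n\ell)/C$. The function $\mathcal E$ never increases, at least half of the blocks are good, and a block has length $(4j+1)\ell\le C\log Pe$. With (4) this proves (3). ∎

The theorem also controls the other moments used in [1], taken with the flux weight. For two equal streams with and without dye, the maximum principle gives $|c-\bar c|\le\bar c$. Then $M_i\le M_2$ for $i\ge2$, and $M_1\le M_2^{1/2}$. The pressure drop per unit length differs from that of a straight pipe only by $O(\varepsilon+Re)$. Thus an arbitrarily weak deformation of the wall reduces the mixing length from order $Pe$ to order $\log Pe$, below the $Pe^{1/4}$ of elastic turbulence, without additives or moving parts.

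The result is asymptotic. We have not estimated the constants, and slowly varying elements make them large, so no advantage over an existing device is claimed at a particular $Pe$. We have also not shown that a periodic order of elements suffices, or that the final decay rate is independent of $Pe$.

---

**Note 1. The flow in a nearly circular pipe.** Let $|\cdot|_{i;z}$ be the $C^{i,1/2}$ norm on the unit slab at $z$. We use the following classical fact. In the straight pipe, the problem $-\Delta U+\nabla P=F$, $\nabla\cdot U=0$, with no slip, zero flux and $\sup_z|F|_{4;z}<\infty$, has a unique bounded solution $U=\mathcal SF$. For some $\gamma>0$,
$$|\mathcal SF|_{6;z}\le C\sup_{z'}e^{-\gamma|z-z'|}|F|_{4;z'} .$$
This is the exponentially weighted (Saint-Venant) energy estimate [18], followed by local Schauder estimates [19].

Map the straight pipe onto the deformed one by a radial stretching $\Xi$ that preserves $z$, and set $U=(\det D\Xi)\,D\Xi^{-1}(u\circ\Xi)$. This preserves incompressibility, no slip and the flux. Equation (1), multiplied by $D\Xi^T$, becomes $-\Delta U+\nabla P=\mathcal R_h(U)$. The term $\mathcal R_h$ is local. On the unit ball about $we_z$ it is bounded and Lipschitz from $C^{6,1/2}$ to $C^{4,1/2}$, slab by slab, with constants $O(\|h\|_{C^8}+Re)$.

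The equation $U=we_z+\mathcal S\mathcal R_h(U)$ is therefore solved by contraction. Suppose a solenoidal no-slip field $U'$ in the same ball has the same flux and satisfies the equation up to a residual $F$. The same contraction in the weighted norm gives
$$|U-U'|_{6;z}\le C\sup_{z'}e^{-\gamma|z-z'|}|F|_{4;z'}. \tag{21}$$
The ratio $U_z/w$ is close to 1, so $U_\perp/U_z$ is uniformly $C^5$ up to the wall. It is tangent to the wall, because the normal velocity vanishes to second order.

For our pipe, compare $u$ with $(v/\ell,\,w_p)$ and the pressure $-4\int\nu_p\,dz+q/\ell$, where $\tau=z/\ell$. By (5) this field is exactly solenoidal, vanishes on the wall and has the right flux. Its residual is $O(\ell^{-2}+Re/\ell)$. By (21), the streamline field in the variable $\tau$ differs from the lubrication one by $O(\ell^{-1}+Re)$ in $C^5$.

Next compare two pipes with the same first $n$ elements. The residual vanishes for $z<(n+\frac13)\ell$. In the $i$-th element, $i\le n$, their streamline fields thus differ by at most $C\ell e^{-\gamma\ell(n-i+1/3)}$.

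It remains to normalize the flux measure at a joint. Solve the plane Stokes problem with divergence $u_z-w$ and zero boundary values, and call the solution $v_*$. The flow of $v_*/((1-t)u_z+tw)$, $0\le t\le1$, carries $u_z\,dx$ to $\mu$, by Moser's argument. This change of coordinates is the identity when $u_z=w$. It is Lipschitz in $u_z$, from $C^{6,1/2}$ to $C^3$. Gronwall's inequality over a unit interval of $\tau$ now gives (17).

**Note 2. Proof of (15).** Here $|\cdot|$ applied to a function outside an integral is its unweighted $L^2(\mathbb D)$ norm. Let $\mathcal Y_0=\{\phi:w\phi\in L^2\}$ and $\mathcal Y_1=\{\phi:w\phi\in H^1_0\}$. By Hardy's inequality, the norm of $\mathcal Y_1$ is equivalent to $|w\nabla\phi|+|\phi|$, and also to $|w\nabla\phi|+|w\phi|$.

For $s<1/2$ one has $[L^2,H_0^1]_s=H^s(\mathbb D)$ [20]. So $N$ is equivalent to the dual norm of $[\mathcal Y_0,\mathcal Y_1]_s$ under $\langle\cdot,\cdot\rangle$. It suffices to bound the adjoint operators on $\mathcal Y_0$ and $\mathcal Y_1$. For composition with a bi-Lipschitz map this is immediate, since $w\circ g$ is comparable to $w$. The bound depends only on the Lipschitz constants.

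For $\Pi$, write $\kappa$ for $2^{-j}$. Then $\psi=\Pi\phi$ is defined by
$$\mathcal B(\psi,\chi):=\int(w\psi\chi+\kappa\nabla\psi\cdot\nabla\chi)=\int w\phi\chi\qquad(\chi\in H^1).$$
Put $\delta^3=16\kappa$, assume $\delta\le1/4$, and let $\hat w=\max(w,\delta)$. The gradient of $\hat w$ has length at most 2 and vanishes where $w<\delta$. For $i=1,2$, Young's inequality gives
$$\mathcal B(\psi,\hat w^i\psi)\ge\tfrac12A_i(\psi),\qquad A_i(\psi)=\int\hat w^i\big(w\psi^2+\kappa|\nabla\psi|^2\big).$$

Integration along radii gives $\int_{w<\delta}\psi^2\le C\int_{\delta<w<2\delta}\psi^2+C\delta^2\int_{w<2\delta}|\nabla\psi|^2$. Hence $|\hat w\psi|^2\le CA_1(\psi)\le C|w\phi|\,|\hat w\psi|$. This bounds $\Pi$ on $\mathcal Y_0$.

Now let $\phi$ have norm 1 in $\mathcal Y_1$. Use a cutoff on the scale $\delta$ to split $\phi=\phi_1+\phi_2$, with $\phi_1$ supported in $w\ge\delta$ and $\phi_2$ in $w\le2\delta$. Then $|\hat w\nabla\phi_1|\le C$ and $\int w\hat w^2\phi_2^2\le C\kappa$. For $\chi=\psi-\phi_1$,
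$$\tfrac12A_2(\chi)\le\int w\phi_2\hat w^2\chi-\kappa\int\nabla\phi_1\cdot\nabla(\hat w^2\chi)\le C\kappa^{1/2}A_2(\chi)^{1/2},$$
where we used $16\kappa\le w\hat w^2$ on $w>\delta$. Thus $A_2(\chi)\le C\kappa$ and $|w\nabla\psi|\le C$. Together with the bound on $\mathcal Y_0$, this bounds $\Pi$ on $\mathcal Y_1$, uniformly in $j$.
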